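\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\p{\partial}
\def\n{\nabla}
\def\e{\epsilon}
\def\d{\delta}
\def\a{\alpha}
\def\b{\beta}
\def\om{\omega_{n-1}}
\def\G{\Gamma_2}
\def\Gb{\overline{\Gamma}_2}
\def\cA{\mathcal A}
\def\cW{\mathcal W}
\def\cO{\mathcal O}
\def\fm{\mathfrak m}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[The Penrose inequality for the Gauss-Bonnet-Chern mass]{The optimal Penrose inequality for the second Gauss-Bonnet-Chern mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

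\begin{abstract}
We prove the optimal Penrose inequality for the Gauss-Bonnet-Chern mass $m_2$, together with its rigidity statement, in every dimension $n\ge5$. The manifold is asymptotically flat of the same order as the Schwarzschild solution of Gauss-Bonnet gravity, and its Schouten tensor lies in the closure of the cone $\Gamma_2$. It need not be a graph, conformally flat or spin, and the horizon need not be connected or convex. The proof uses a fully nonlinear version of Bray's conformal flow, along which the mass is controlled by a pointwise divergence identity.
\end{abstract}

\maketitle

\section{Introduction}

The Riemannian Penrose inequality bounds the ADM mass from below by the area of the horizon. Let $(M^n,g)$ be smooth, connected and complete, possibly with compact boundary. We call it asymptotically flat (AF) of order $\tau$ if the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^n$ and, in these coordinates,
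$$|\p^j(g-\d)|=O(r^{-\tau-j}),\qquad j=0,1,2.$$
Here $\d$ is the Euclidean metric and $r=|x|$. If $\tau>\frac{n-2}2$, the scalar curvature $R$ is nonnegative and integrable, and $\p M$ is an outermost minimal hypersurface, the inequality reads
$$m_{ADM}\ge\frac12\Big(\frac{|\p M|}{\om}\Big)^{\frac{n-2}{n-1}},$$
where $\om$ is the area of the unit sphere. It is due to Huisken-Ilmanen \cite{HI} and Bray \cite{Bray} for $n=3$ and to Bray-Lee \cite{BL} for $n\le7$. For higher dimensions see Bi-Zhu \cite{BZ}.

Ge, Wang and Wu \cite{GWW} attached a mass to the Gauss-Bonnet curvature
$$L_2=|Rm|^2-4|\Ric|^2+R^2,$$
and more generally to each Lovelock curvature $L_k$; see also Li-Nguyen \cite{LN}. Using Chern's form, Wang and Wu \cite{WW} showed that this mass is a flux of the Lovelock tensor
$$\mathcal E^i{}_j=-\tfrac18\,\d^{i\,i_1i_2i_3i_4}_{j\,j_1j_2j_3j_4}{R_{i_1i_2}}^{j_1j_2}{R_{i_3i_4}}^{j_3j_4}.$$
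We take their formula as the definition.

\begin{defi}\cite{GWW,WW}
Let $n\ge5$, and let $(M^n,g)$ be AF of order $\tau>\frac{n-4}3$ with $L_2$ integrable. The Gauss-Bonnet-Chern mass (GBC mass) is
\begin{equation}\label{mass}
m_2=-\frac{(n-5)!}{2(n-1)!\,\om}\lim_{r\to\infty}\int_{S_r}\mathcal E(r\p_r,\nu)\,d\sigma^g,
\end{equation}
where $S_r$ is the coordinate sphere. The limit exists and is independent of the coordinates.
\end{defi}

Throughout the paper we put
$$\a=\frac{n-4}2 .$$
The model is the Schwarzschild metric of Gauss-Bonnet gravity,
$$g_m=\Big(1+\frac m{2r^\a}\Big)^{4/\a}\d=\frac{d\rho^2}{1-2m\rho^{-\a}}+\rho^2g_{\mathbb S^{n-1}}.$$
It is AF of order $\a$ and has $L_2=0$ and $m_2=m^2$. For $m>0$ its horizon is the sphere $\rho^\a=2m$, and we call $\{\rho^\a>2m\}$ the Schwarzschild exterior.

Problem 3 of \cite{GWW} asks for the Penrose inequality for the GBC mass on general AF manifolds. Following Lam \cite{Lam}, the optimal inequality was proved in \cite{GWW} for graphs in $\R^{n+1}$ with convex horizon. For graphs of higher codimension see \cite{LWX,dSG}. In \cite{GWW2} the same authors treated conformally flat metrics with $R\ge0$ and $L_2\ge0$ outside a convex body, on whose boundary the conformal factor is constant. The bound obtained there involves the Euclidean area of the horizon and is not optimal.

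We keep the curvature condition of \cite{GWW2}, written in terms of the Schouten tensor $A_g=\frac1{n-2}\big(\Ric-\frac R{2(n-1)}g\big)$, and remove conformal flatness and the conditions on the shape of the horizon. With $W$ the Weyl tensor one has $L_2=|W|^2+8(n-2)(n-3)\sigma_2(A_g)$. Thus $A_g$ lies in the closed G\aa rding cone $\Gb$ if and only if
\begin{equation}\label{hyp}
R\ge0\qquad\text{and}\qquad L_2\ge|W|^2 .
\end{equation}
Let $\cA(g)$ be the least area needed to enclose $\p M$, and let $K(g)$ be the largest enclosing region whose boundary has this area (see Section 4).

\begin{thm}\label{main}
Let $n\ge5$ and let $(M^n,g)$ be AF of order $\frac{n-4}2$, with $L_2$ integrable and $A_g\in\Gb$. Assume that $\p M\neq\emptyset$ has mean curvature $H\le0$ with respect to the normal pointing into $M$. Then
\begin{equation}\label{penrose}
m_2\ge\frac14\Big(\frac{\cA(g)}{\om}\Big)^{\frac{n-4}{n-1}}.
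\end{equation}
If equality holds, then $M\setminus K(g)$ is isometric to a Schwarzschild exterior.
\end{thm}

The boundary is called strictly outer-minimizing if every other hypersurface enclosing it has larger area. In this case Theorem \ref{main} takes the familiar form.

\begin{coro}\label{cor}
If in addition $\p M$ is minimal and strictly outer-minimizing, then
$$m_2\ge\frac14\Big(\frac{|\p M|_g}{\om}\Big)^{\frac{n-4}{n-1}},$$
with equality if and only if $(M,g)$ is the closure of a Schwarzschild exterior.
\end{coro}

For conformally flat metrics \eqref{hyp} just says $R\ge0$ and $L_2\ge0$, and to our knowledge Corollary \ref{cor} is new already in this class. The decay order in Theorem \ref{main} is that of the model; any faster decay gives $m_2=0$. We make no claim about slower decay, about $L_2\ge0$ without \eqref{hyp}, or about the masses $m_k$ with $k\ge3$.

The strategy is Bray's \cite{Bray}: shrink the metric conformally outside the horizon in such a way that the least enclosing area is preserved and the mass does not increase. Bray uses harmonic functions, and he obtains the monotonicity of the mass from the positive mass theorem. Neither tool is adapted to $m_2$. We move instead in steps of size $\e$, each given by a Dirichlet problem for $\sigma_2$, and prove two facts.
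\begin{enumerate}
\item[(i)] One step increases a quasi-local version of $\sqrt{m_2}$ by at most $O(\e^2)$, and the total loss of area in $O(1/\e)$ steps is $O(\e^{1/4})$. (Proposition \ref{step} and the proof of Proposition \ref{quasi})
\item[(ii)] After $O(1/\e)$ steps, \eqref{penrose} follows from the Minkowski inequality in $\R^n$. (Lemma \ref{end})
\end{enumerate}
Both estimates in (i) come from one divergence identity, Lemma \ref{identity}. The argument uses neither the positive mass theorem nor the Penrose inequality for the ADM mass.

Section 2 collects the algebra of $\G$ and the two analytic results that we quote. In Section 3 the end is replaced by an exact Schwarzschild end. Section 4 deals with enclosures of least area and Section 5 with the divergence identity. The flow is constructed in Section 6. We prove \eqref{penrose} in Section 7 and treat equality in Section 8.

\section{The Schouten tensor and the cone $\G$}

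For symmetric 2-tensors put
$$T(P)=(\tr P)g-P,\qquad \la P,Q\ra=T(P)\cdot Q=\tr P\tr Q-P\cdot Q .$$
This is a Lorentzian inner product, $\la P,P\ra=2\sigma_2(P)$, and $\G=\{\tr P>0,\ \sigma_2(P)>0\}$ is its open future cone. The cone depends only on the conformal class of $g$. We write $P\succeq Q$ if $P-Q\in\Gb$. The following facts hold in any Lorentzian vector space.
\begin{enumerate}
\item[(a)] If $P,Q\succeq0$, then $\la P,Q\ra\ge0$. If equality holds and $P,Q\ne0$, then $P$ and $Q$ are proportional null vectors.
\item[(b)] If $P\in\G$ and $\la P,Q\ra=0$, then $\la Q,Q\ra\le0$.
\item[(c)] $\sqrt{\sigma_2}$ is concave and superadditive on $\Gb$.
\end{enumerate}
For a covector $\xi$ the tensors $\xi\otimes\xi$ and $D(\xi)$ below are null and lie in $\Gb$, and hence $F(\xi)\succeq0$:
$$D(\xi)=|\xi|^2g-\frac n2\,\xi\otimes\xi,\qquad F(\xi)=|\xi|^2g-2\,\xi\otimes\xi=D(\xi)+\a\,\xi\otimes\xi .$$
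Since $T(P)(\xi,\xi)=\la P,\xi\otimes\xi\ra$, the tensor $T(P)$ is nonnegative for $P\succeq0$ and positive definite for $P\in\G$. Direct computation gives
\begin{gather}
T(D(\xi))=\frac{n-2}2|\xi|^2g+\frac n2\,\xi\otimes\xi,\qquad \la F(\xi),D(\xi)\ra=(n-1)\a|\xi|^4,\label{TD}\\
\Ric(\xi,\xi)+\a\,T(A_g)(\xi,\xi)=\la A_g,D(\xi)\ra.\label{ric}
\end{gather}
The nonnegativity of \eqref{ric} for $A_g\succeq0$ is the case $k=2$ of the Ricci estimate of Guan, Viaclovsky and Wang \cite{GVW}. The Bianchi and Ricci identities read
\begin{equation}\label{div}
\dv T(A_g)=0,\qquad \dv T(\n^2u)=-\Ric(\n u,\cdot).
\end{equation}

Under a conformal change,
$$A_{e^{-2u}g}=A_g+B[u],\qquad B[u]=\n^2u-\tfrac12F(du).$$
The sign of the gradient term was already exploited in \cite{GWW2}. We use it as follows.

\begin{lem}\label{cut}
Let $P\in\G$ and $P+B[u]\in\G$, with $\sigma_2(P+B[u])\ge\sigma_2(P)$. If $\vartheta$ is smooth and convex with $0\le\vartheta'\le1$, then $\vartheta(u)$ has the same two properties as $u$.
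\end{lem}
\begin{proof}
We have $B[\vartheta(u)]=\vartheta'B[u]+\vartheta''du\otimes du+\frac12\vartheta'(1-\vartheta')F(du)$. Hence $P+B[\vartheta(u)]\succeq(1-\vartheta')P+\vartheta'(P+B[u])$, and (c) applies.
\end{proof}

For $g=e^{2v(r)}\d$ write $z=-rv'=\frac{2y}{1+y}$. With $D$ taken in the Euclidean metric,
\begin{equation}\label{radial}
A_g=\frac2{r^2(1+y)^2}\big(y\,D(dr)+(ry'+\a y)\,dr\otimes dr\big).
\end{equation}
So, when $y>0$, we have $A_g\succeq0$ if and only if $r^\a y$ is nondecreasing. The metric $g_m$ has $r^\a y=m/2$.

We quote two results. The first is due to B. Guan.

\begin{thm}\label{guan}\cite{Guan}
Let $(\overline\Omega,g)$ be a compact manifold with smooth boundary, $P$ a smooth symmetric 2-tensor and $f$ a smooth positive function. Suppose that $\underline u\in C^\infty(\overline\Omega)$ satisfies $P+B[\underline u]\in\G$ and $\sigma_2(P+B[\underline u])\ge f$. Then there is $u\in C^\infty(\overline\Omega)$ with $u\ge\underline u$, $u=\underline u$ on $\p\Omega$, $P+B[u]\in\G$ and $\sigma_2(P+B[u])=f$.
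\end{thm}

The second is the extended Minkowski inequality of Agostiniani, Fogagnolo and Mazzieri, which goes back to Huisken for outer-minimizing sets. We write $H_+=\max(H,0)$.

\begin{thm}\label{mink}\cite{AFM}
Let $E\subset\R^n$ be a bounded open set with smooth boundary, and let $\om\rho^{n-1}$ be the least perimeter of a bounded set containing $E$. Then $\int_{\p E}H_+\ge(n-1)\om\rho^{n-2}$.
\end{thm}

In \cite{AFM} this is stated with $|H|$. The mean curvature enters the proof only through H\"older's inequality, which is used to bound $\int_{\p E}|\n u_p|^{p-1}H$ from above, $u_p$ being the $p$-capacitary potential. So $H_+$ may be used in place of $|H|$.

\section{Reduction to a Schwarzschild end}

In this section $g$ is as in Theorem \ref{main}. For $\ell_j\to\infty$ put $t_j=\ell_j^{-\a}$ and write the rescaled metrics as $g(\ell_jx)=\d+t_jh_j(x)$. The $h_j$ are bounded in $C^2_{loc}(\R^n\setminus\{0\})$. After passing to a subsequence they converge to some $h$, in $C^1_{loc}$ and weakly-$*$ in $W^{2,\infty}_{loc}$, and $|\p^2h|\le C|x|^{-n/2}$. Let $A(h)$ denote the linearized Schouten tensor and put $h^m=\frac{2m}\a r^{-\a}\d$.

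\begin{lem}\label{blow}
There is $m\ge0$ such that $h$ and $h^m$ have the same linearized curvature tensor. Moreover $m_2=m^2$.
\end{lem}
\begin{proof}
As in Herzlich \cite{H} and \cite{WW}, we start from the Bianchi identity. For $f=-r^{-\a}/\a$ we have $\n^2f=r^{-n/2}D(dr)+O(r^{-n/2-\a})$, so
$$\dv(T(A_g)\n f)=r^{-n/2}\la A_g,D(dr)\ra+O(r^{-n-\a}).$$
The flux of $T(A_g)\n f$ through $S_r$ is bounded. Hence the nonnegative function $r^{-n/2}\la A_g,D(dr)\ra$ is integrable on the end. In the limit, $A(h)\succeq0$ and $\la A(h),D(dr)\ra=0$. By (a), $A(h)=\mu D(dr)$ with $\mu\ge0$. By \eqref{TD} the linearized Bianchi identity becomes
$$\frac{n-2}2d\mu+\frac n2\Big(\p_r\mu+\frac{n-1}r\mu\Big)dr=0 .$$
Therefore $\mu=mr^{-n/2}$ for a constant $m\ge0$, that is, $A(h)=A(h^m)$.

The linearized Ricci tensor of $h-h^m$ vanishes. So the components of its linearized curvature tensor are harmonic on $\R^n\setminus\{0\}$. They are bounded by $C|x|^{-n/2}$ and $0<n/2<n-2$, so they vanish.

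Finally, average \eqref{mass} over the radii in $[\ell_j,2\ell_j]$ with a smooth weight. Up to an error $O(t_j)$, the rescaled integrand is a linear combination, with smooth coefficients, of the expressions
$$\d^{a\,a_1a_2a_3a_4}_{b\,b_1b_2b_3b_4}\,\p_{a_1}\p_{b_1}(h_j)_{a_2b_2}\,\p_{a_3}\p_{b_3}(h_j)_{a_4b_4}.$$
By antisymmetry, $\p_{a_1}$ can be moved in front of the whole product. These expressions therefore converge in the sense of distributions to the same expressions in $h$, which depend only on the linearized curvature of $h$. Thus $m_2(g)=m_2(g_m)=m^2$.
\end{proof}

From now on $m=\sqrt{m_2}$, and \eqref{penrose} reads $2m\ge(\cA(g)/\om)^{\a/(n-1)}$.

\begin{prop}\label{density}
For every $\sigma>0$ there is a metric $g_0$ on $M$ with $A_{g_0}\succeq0$ such that
\begin{enumerate}[\rm(1)]
\item $g_0=g$ outside $\{r>1/\sigma\}$, and $|g_0-g|+r|\p(g_0-g)|\le\sigma$ on the end;
\item after a dilation of the coordinates, $g_0=g_{m_0}$ outside a compact set, where $m_0>0$ and $|m_0-m|\le\sigma$.
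\end{enumerate}
\end{prop}
\begin{proof}
We work in the rescaled coordinates, with $t=t_j$ and $j$ large. By Lemma \ref{blow} and the Saint-Venant theorem, $h-h^m=\mathcal L_\xi\d$ on $\{\frac12<r<3\}$. The field $\xi$ is $C^2$, because $\p^2\xi$ is a linear combination of first derivatives of $\mathcal L_\xi\d$. Choose a smooth field $\xi'$ with compact support in this annulus such that $h'=h^m+\mathcal L_{\xi'}\d$ satisfies $\|h_j-h'\|_{C^1}\le\sigma$ on $\{1\le r\le2\}$ for large $j$. Let $\chi$ be a fixed cut-off function, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and put
$$g'=\chi\,(\d+th_j)+(1-\chi)(\mathrm{id}+t\xi')^*g_{tm}.$$
Outside $\{1\le r\le2\}$ we have $A_{g'}\succeq0$. On this annulus,
$$A_{g'}=t\big(\chi A(h_j)+(1-\chi)A(h^m)+O(\sigma)\big)+O(t^2)\succeq-C\sigma t\,g'$$
for large $j$, with $C=C(n)$.

Fix a smooth convex function $\zeta$ on $[0,4]$ with $\zeta=0$ on $[0,\frac12]$ and $\zeta'>0$ on $(\frac12,4]$. Let $u=L\sigma t\,\zeta(r)$. With respect to $g'$, as $j\to\infty$,
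$$B[u]=L\sigma t\Big(\zeta''dr\otimes dr+\zeta'\big(r^{-1}(\d-dr\otimes dr)+o(1)\big)\Big)\succeq cL\sigma t\,\zeta'g',$$
because $\d-dr\otimes dr\in\G$. For a suitable $L=L(n)$, the metric $e^{-2u}g'$ therefore has Schouten tensor in $\Gb$ up to $r=4$.

On $\{3\le r\le4\}$ this metric is radial. In the notation of \eqref{radial}, $r^\a y$ is positive, nondecreasing and equal to $t(m/2+O(\sigma))$. Replace $r^\a y$ by a smooth nondecreasing function which agrees with it near $r=3$ and is constant for $r\ge4$, the constant being at most the original value at $r=4$. Integrating, we obtain a metric with Schouten tensor in $\Gb$. For $r\ge4$ it equals $(1+O(t))\,g_{tm'}$ with a constant factor, where $m'>0$ and $m'=m+O(\sigma)$. Scaling back and renaming $\sigma$ completes the proof.
\end{proof}

\section{Enclosures of least area}

Attach a collar to $M$ along $\p M$ and extend the metric smoothly. An \emph{enclosure} is a bounded set of finite perimeter which contains the collar. Its area $|\p E|_g$ is the perimeter in the interior of the enlarged manifold, and $\cA(g)$ is the infimum of these areas.

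Minimizers are confined to a compact set which depends only on the bi-Lipschitz constant of $g$ relative to a fixed AF metric. To see this, let $E$ minimize among the enclosures contained in some large compact region, and put $V(s)=|E\cap\{r>s\}|$. The isoperimetric inequality outside a ball bounds $V$. Combined with comparison of $E$ and $E\setminus\{r>s\}$, it gives $V^{(n-1)/n}\le-CV'$. So $V$ vanishes beyond a controlled radius. In particular minimizers exist and $\cA(g)>0$. Since
\begin{equation}\label{submod}
|\p(E\cup E')|+|\p(E\cap E')|\le|\p E|+|\p E'|,
\end{equation}
there is a largest minimizer $K(g)$, which we take to be closed.

We recall the regularity of a set that minimizes perimeter outside a smooth obstacle (see \cite{SWZ} and \cite[Theorem 1.3]{HI}). Its boundary is $C^{1,1}$ near the obstacle. Off the obstacle it is a smooth minimal hypersurface, except for a compact set of dimension at most $n-8$. Its mean curvature is nonnegative, and it agrees with that of the obstacle almost everywhere on the contact set. Hence, if $H\le0$ on $\p M$, then $\p K(g)$ is smooth and minimal outside the singular set.

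The next lemma disposes of the singular set. Roundings of this kind were used by Gromov \cite{Gr}.

\begin{lem}\label{smooth}
Let $K$ be a compact region whose boundary is $C^{1,1}$ outside a compact set $\mathcal S$ with $\mathcal H^{n-4}(\mathcal S)=0$. Let $j\in\{1,3\}$ and $\sigma>0$. Then the $\sigma$-neighborhood of $K$ contains a compact region $K'$ with smooth boundary, containing $K$ in its interior, such that
$$\int_{\p K'}H_+^j\le\int_{\p K\setminus\mathcal S}H_+^j+\sigma .$$
\end{lem}
\begin{proof}
Cover $\mathcal S$ by finitely many small geodesic balls of radii $s_i$ with $\sum s_i^{n-4}$ as small as we please. Their boundaries contribute at most $C\sum s_i^{n-4}$ to the integral. A neighborhood of the rest of $\p K$ is a $C^{1,1}$ graph over a smooth hypersurface. Mollify the graph and push it slightly outwards; this changes the integral arbitrarily little. By Sard's theorem we may enlarge the radii slightly so that all these hypersurfaces are in general position.

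Near its boundary, the union of the regions so obtained has the form $\{\min_a\varphi_a\le0\}$, where the functions $\varphi_a$ that vanish at a given boundary point have independent differentials. Replace the minimum by a regularized minimum at scale $s$, that is, by its convolution with an even mollifier of radius $s$. The gradient of the resulting function is a convex combination of the $d\varphi_a$, so its length is bounded below. By concavity its Hessian is bounded above. Thus $H_+$ is bounded on the new boundary, independently of $s$. The area of the modified part tends to $0$ with $s$.
\end{proof}

\begin{lem}\label{area}
Let $K=K(g)$, and let $u\ge0$ be bounded, Lipschitz and zero near $K$. Put $g'=e^{-2u}g$ and $\tilde K=K(g')$. Then $K\subset\tilde K$ and
$$\cA(g')\ge\cA(g)-(n-1)\int_{\tilde K\setminus K}|\n u|\,dv_g .$$
\end{lem}
\begin{proof}
Since $g'=g$ near $K$, we have $|\p(\tilde K\cap K)|_{g'}\ge|\p K|_{g'}$. By \eqref{submod}, $\tilde K\cup K$ is a minimizer for $g'$, so $K\subset\tilde K$. For almost every $s>0$ the set $\tilde K\cap\{u<s\}$ is an enclosure, and therefore
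$$|\p\tilde K\cap\{u<s\}|_g\ge\cA(g)-|\tilde K\cap\{u=s\}|_g .$$
Multiply by $(n-1)e^{-(n-1)s}$, integrate over $s>0$ and apply the coarea formula.
\end{proof}

\section{A divergence identity}

The difference of the Schouten tensors of $g$ and $e^{-2u}g$ is exactly a Hessian in the metric halfway between them. This leads to the following formula of Bochner-Reilly type.

\begin{lem}\label{identity}
Let $g$ be any metric and $u$ a smooth function. Put $\bar g=e^{-u}g$, $B=A_{e^{-2u}g}-A_g$ and $\hat A=A_g+\frac12B$, and let
$$\phi=\cosh\frac{\a u}{\sqrt6},\qquad\psi=\sqrt6\,\sinh\frac{\a u}{\sqrt6}.$$
With all operations taken in the metric $\bar g$, the vector field
$$Z=\phi\,T(B)\n u-\psi\,T(A_{\bar g})\n u+\frac{n-1}{24}\,\psi\,|du|^2\n u$$
satisfies
\begin{equation}\label{key}
\dv Z=\phi\la B,B\ra-\phi\la\hat A,D(du)\ra-\psi\la\hat A,B\ra-\frac{(n-1)\a}{12}\,\phi\,|du|^4 .
\end{equation}
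\end{lem}
\begin{proof}
Apply the conformal transformation law to $\bar g$ and the functions $\pm u/2$. This gives
$$B=\n^2u,\qquad A_{\bar g}=\hat A+\tfrac18F(du).$$
Write $I=|du|^2\Delta u$, $J=\n^2u(\n u,\n u)$ and $\bar T=T(A_{\bar g})$. Primes denote derivatives in $u$. By \eqref{ric} and \eqref{div},
\begin{align*}
\dv(\phi\,T(B)\n u)&=\phi\la B,B\ra-\phi\la A_{\bar g},D(du)\ra+\a\phi\,\bar T(\n u,\n u)+\phi'(I-J),\\
\dv(\psi\,\bar T\n u)&=\psi\la A_{\bar g},B\ra+\psi'\,\bar T(\n u,\n u),\\
\dv(\psi|du|^2\n u)&=\psi(I+2J)+\psi'|du|^4 .
\end{align*}
Moreover $\la F(du),B\ra=(n-3)I+2J$, $\psi'=\a\phi$ and $\phi'=\frac{n-4}{12}\psi$. The terms $\bar T(\n u,\n u)$ cancel. The coefficients of $\psi I$ and $\psi J$ in $\dv Z$ are
$$\frac{n-4}{12}-\frac{n-3}8+\frac{n-1}{24}=0,\qquad-\frac{n-4}{12}-\frac14+\frac{n-1}{12}=0 .$$
By \eqref{TD} the coefficient of $\phi|du|^4$ is $(n-1)\a(\frac1{24}-\frac18)$.
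\end{proof}

We need the flux of $Z$ through two kinds of level sets of $u$.

\begin{lem}\label{flux}
{\rm(1)} Suppose that $u=0$ on a hypersurface with unit normal $\nu$ and $\p_\nu u\ge0$. Then $\bar g(Z,\nu)\le H_+^3$, where $H$ is the mean curvature in the metric $g$.

{\rm(2)} Suppose that $g=e^{2v}\d$ near $S_r$, and that $u$ and $v$ are constant on $S_r$. Put $z=-r\p_rv$, $\tilde z=z+r\p_ru$, $\bar\rho=re^{v-u/2}$ and $G(z)=z^2-z^3/3$. Then on $S_r$
$$\bar g(Z,\nu)=\frac{n-1}{\bar\rho^3}\Big(\phi\,\big(1-\tfrac{z+\tilde z}2\big)(\tilde z-z)^2-\frac\psi2\big(G(\tilde z)-G(z)\big)\Big).$$
\end{lem}
\begin{proof}
On a level set of $u$ we have $T(B)(\nu,\nu)=\bar Hu_\nu$, where $\bar H$ is the mean curvature in $\bar g$. In case (1), $\phi=1$ and $\psi=0$, so
$$\bar g(Z,\nu)=\Big(H-\frac{n-1}2u_\nu\Big)u_\nu^2\le H_+^3 .$$
In case (2) put $x=\tilde z-z$ and $\bar z=(z+\tilde z)/2$. Then
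$$u_\nu=\frac x{\bar\rho},\qquad\bar H=\frac{(n-1)(1-\bar z)}{\bar\rho},\qquad T(A_{\bar g})(\nu,\nu)=\frac{(n-1)(2\bar z-\bar z^2)}{2\bar\rho^2}.$$
The claim follows from $G(\tilde z)-G(z)=x(2\bar z-\bar z^2-x^2/12)$.
\end{proof}

\section{A discrete conformal flow}

In Sections 6 and 7 we fix a metric $g_0$ given by Proposition \ref{density}. Thus $g_0=g_{m_0}=e^{2v_0}\d$ for $r\ge r_0$, where $v_0$ is positive and decreasing. Let $M_s$ be the compact region bounded by $S_s$.

We first fix two constants that depend only on $g_0$. Let $\varphi$ solve
$$\Delta_{g_0}\varphi=\tfrac{n-2}2(\tr A_{g_0}+n)\varphi\ \text{ in }M_{2r_0},\qquad\varphi|_{\p M}=1,\qquad\varphi|_{S_{2r_0}}=0 .$$
It is positive on $S_{r_0}$. Choose $\Lambda\ge3$ so that
\begin{equation}\label{Lambda}
3e^{-\a(\Lambda-1)/2}\le\min_{S_{r_0}}\varphi^{\a/(n-2)}.
\end{equation}
Then choose $r_1\ge2r_0$ so that $K(g')\cap M\subset M_{r_1-1}$ whenever $e^{-2\Lambda}g_0\le g'\le g_0$.

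Next come three parameters, chosen in this order: a small $\eta>0$, a large radius $r_2$ and a small $\b>0$. We require
\begin{equation}\label{r2}
\eta\log(r_2/r_1)\ge v_0(r_1)+\Lambda+2,\qquad m_0(1+m_0)r_2^{-\a}\le\eta .
\end{equation}
The symbol $C_*$ stands for constants which depend on $g_0$, $\eta$ and $r_2$, but not on $\b$ or on the functions $w$ below. Only finitely many of them occur, and we take $\b$ so small that $(1+C_*)\b\le\eta^5$ for each one. The purpose of $\b$ is to make the equations nondegenerate.

For $w\in C^\infty(M_{r_2})$ put
$$g_w=e^{-2w}g_0,\qquad P_w=A_{g_w}+\b g_0,\qquad z_w=r\p_r(w-v_0)\big|_{S_{r_2}} .$$

\begin{defi}
The class $\cW$ consists of the functions $w$ such that
\begin{enumerate}[\rm(W1)]
\item $0\le w\le\Lambda$, $w=0$ near $\p M$, and $w=\max w$ on $S_{r_2}$;
\item $P_w\in\G$, and $\sigma_2(g_0^{-1}P_w)=\sigma_2(g_0^{-1}P_0)$ for $r\ge r_1$;
\item $z_w\le\eta$.
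\end{enumerate}
For $w\in\cW$ the \emph{quasi-local mass} is
$$\fm(w)=\rho_w^\a\,\|z_w\|,$$
where $\rho_w=r_2e^{v_0(r_2)-\max w}$ is the radius of $S_{r_2}$ in $g_w$, and $\|\cdot\|$ is the root mean square over $S_{r_2}$.
\end{defi}

By (W1), $z_w\ge0$. By \eqref{r2}, $0\in\cW$ and $\fm(0)=m_0(1+\frac{m_0}2r_2^{-\a})$ differs from $m_0$ by at most $\eta$. We extend $w$ by a constant outside $M_{r_2}$, and write $\cA(w)=\cA(g_w)$ and $K(w)=K(g_w)$.

\begin{prop}\label{step}
There are $\e_0,C>0$, depending only on $n$, with the following property. Let $w\in\cW$ and $\eta\le\e\le\e_0$, with $\max w+\e\le\Lambda$. Then there is a smooth $u'\ge0$, vanishing near $K(w)$, such that $w'=w+u'\in\cW$, $\e-\e^2\le\max w'-\max w\le\e$, and
\begin{align}
\fm(w')&\le\fm(w)+C\e^2(1+\fm(w)),\label{massup}\\
\int_{M_{r_2}}|du'|_{g_w}^4\,dv_{g_w}&\le C\e^2(1+\fm(w))^2.\label{L4}
\end{align}
\end{prop}

\begin{proof}
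In this proof $g=g_w$ and $A=A_g$, and $g=e^{2v}\d$ for $r\ge r_0$. Put
$$P=\theta A+\b g_0\in\G,$$
where $\theta\equiv1$. For use in Section 8 we allow a second choice when $w=0$: a smooth $\theta$ with values in $[0,1]$, equal to $0$ on $M_{r_0}$ and to $1$ for $r\ge r_1$. In both cases
\begin{equation}\label{theta}
(1-\theta)A\succeq0,\qquad\theta(1-\theta)\la A,A\ra=0 .
\end{equation}

\smallskip\noindent{\it Step 1. The Dirichlet problem.}
By Lemma \ref{smooth} there is a smooth region $K'\supset K(w)$, inside $\{r<r_1\}$ and inside the $\e$-neighborhood of $K(w)$, with $\int_{\p K'}H_+^3\le\b$. Let $\Omega$ be the component of $M_{r_2}\setminus K'$ that contains $S_{r_2}$, and let $\Sigma=\p\Omega\setminus S_{r_2}$. We solve
\begin{equation}\label{pde}
\sigma_2(P+B[u])=\sigma_2(P),\quad P+B[u]\in\G,\qquad u|_\Sigma=0,\quad u|_{S_{r_2}}=\e .
\end{equation}
To construct a subsolution, put
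$$u_c=v-v|_{S_{r_2}}+\e-\eta\log(r_2/r)\qquad(r_1\le r\le r_2).$$
The metric $e^{-2u_c}g$ is a constant multiple of the cone metric $r^{-2\eta}\d$. Its Schouten tensor is $(\eta-\eta^2/2)r^{-2}(\d-2\,dr\otimes dr)$, which lies in $\G$. On the other hand, $\sigma_2(\d^{-1}P)\le C_*\b$ on this annulus, by (W2) and because $\sigma_2(A_{g_0})=0$ there. So for $\b$ small, depending only on $g_0$, $\eta$ and $r_2$,
$$P+B[u_c]=A_{e^{-2u_c}g}+\b g_0\in\G,\qquad\sigma_2(P+B[u_c])\ge\sigma_2(P).$$
By \eqref{r2}, $u_c\le-1$ on $S_{r_1}$. Let $\vartheta$ be smooth and convex, with $\vartheta(s)=0$ for $s\le-\e/2$ and $\vartheta(s)=s$ for $s\ge\e/2$. By Lemma \ref{cut}, $\underline u=\vartheta(u_c)$, extended by zero, is a subsolution. Theorem \ref{guan} gives a smooth solution $u\ge\underline u$ of \eqref{pde}.

Write $B=B[u]$. Equation \eqref{pde} says that $P+B/2\in\G$ is orthogonal to $B$. Hence, by (b),
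\begin{equation}\label{orth}
\la P+B/2,B\ra=0,\qquad\la B,B\ra\le0 .
\end{equation}
The first relation is a linear elliptic equation for $u$ without a term of order zero, so $0<u<\e$ in the interior. On $S_{r_2}$ it follows that $0\le\p_ru\le\p_ru_c$. Thus $z=z_w$ and $\tilde z=z+r\p_ru$ satisfy
\begin{equation}\label{zz}
0\le z\le\tilde z\le\eta .
\end{equation}

Choose $0<c\le\e^2$ with $u>2c$ for $r\ge r_1$. Choose a smooth convex $\vartheta_1$ which vanishes near $0$ and equals $s-c$ for $s\ge2c$. Put $u'=\vartheta_1(u)$, extended by zero. Then $P_{w'}=(1-\theta)A+P+B[u']\in\G$ by Lemma \ref{cut}. The other conditions for $w'\in\cW$ follow from \eqref{pde} and \eqref{zz}.

\smallskip\noindent{\it Step 2. A rough bound.}
In the metric $g_0$,
$$0<\tr P_w=\tr P_0+\Delta w-\tfrac{n-2}2|dw|^2 ,$$
and the same holds for $w+u$ on $\Omega$. Integrate the relation for $w$ over $M_{r_2}$. Then integrate the relation for $w+u$ over $\Omega$, and add the integral of the one for $w$ over $M_{r_2}\setminus\Omega$. The terms on $S_{r_2}$ are bounded by \eqref{zz}, and the term on $\Sigma$ has a favorable sign because $u\ge0$. We obtain
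\begin{equation}\label{rough}
\int_\Omega\big(|du|^2+\tr P_{w+u}\big)\,dv_{g_0}\le C_* .
\end{equation}

\smallskip\noindent{\it Step 3. The main estimate.}
We apply Lemma \ref{identity}, in which
$$\hat A=(P+B/2)+(1-\theta)A-\b g_0 .$$
By (a), \eqref{theta} and \eqref{orth},
\begin{align*}
\la\hat A,D(du)\ra&\ge(1-\theta)\la A,D(du)\ra-\b\la g_0,D(du)\ra,\\
\la\hat A,B\ra&=(1-\theta)\la A,P+B\ra-\b\la g_0,(1-\theta)A+B\ra\\
&\ge(1-\theta)\la A,P+B\ra-\b\la g_0,P_{w+u}\ra .
\end{align*}
By \eqref{rough} the terms containing $\b$ contribute at most $C_*\b$ to the integral of \eqref{key}. By Lemma \ref{flux}(1), the flux of $Z$ into $\Omega$ through $\Sigma$ is at most $\b$.

On $S_{r_2}$ put
$$y=\bar\rho^{\,\a}\|z\|,\qquad X=\bar\rho^{\,\a}(\|\tilde z\|-\|z\|)\ge0,$$
where $\bar\rho=e^{-\e/2}\rho_w$. Then
\begin{equation}\label{yX}
y=e^{-\a\e/2}\fm(w),\qquad\fm(w')=e^{-\a\e/2+\a c}(y+X).
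\end{equation}
By \eqref{zz}, $G(\tilde z)-G(z)\le\tilde z^2-z^2$. Also $\|\tilde z-z\|\ge\|\tilde z\|-\|z\|$ and $\psi\le\a u\phi$. Since $n-4=2\a$, Lemma \ref{flux}(2) shows that the outward flux through $S_{r_2}$ is at least
$$(n-1)\om\phi(\e)\Big((1-\eta)X^2-\frac{\a\e}2X(2y+X)\Big).$$
Put $\mathcal D=(1-\theta)\big(\la A,D(du)\ra+\a u\la A,P+B\ra\big)$; both summands are nonnegative. As $\phi\ge1$ and $\psi\ge\a u$, the divergence theorem gives
\begin{multline}\label{mainest}
\int_\Omega\Big(\frac{(n-1)\a}{12}|du|^4+\mathcal D\Big)dv_{\bar g}\\
\le(n-1)\om\phi(\e)\Big(\frac{\a\e}2X(2y+X)-(1-\eta)X^2\Big)+C\e^5 .
\end{multline}
The left side is nonnegative, so $(1-\eta-\frac{\a\e}2)X^2\le\a\e yX+C\e^5$. Therefore
\begin{equation}\label{X}
X\le\a\e y+C\e^2(1+y).
\end{equation}
Now \eqref{massup} follows from \eqref{yX} and \eqref{X}, since the terms of first order in $\e$ cancel. Estimate \eqref{L4} follows from \eqref{mainest}, \eqref{X} and $|du'|\le|du|$.
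\end{proof}

\section{Proof of the Penrose inequality}

When $\max w$ is large, a level set of the conformal factor lies in the conformally flat region and encloses $\p M$. Its least enclosing area can be estimated by an argument in the spirit of symmetrization for Hessian equations (compare \cite{Tr}).

\begin{lem}\label{end}
If $w\in\cW$ and $\max w\ge\Lambda-1$, then
$$\Big(\frac{\cA(w)}\om\Big)^{\frac\a{n-1}}\le2\fm(w)+\eta .$$
\end{lem}
\begin{proof}
On $\{r_0\le r\le r_2\}$ write $g_w=e^{2v}\d=U^{4/\a}\d$, and let $\lambda$ be the value of $U$ on $S_{r_2}$. Then $U\ge\lambda$. Since $\tr P_w>0$, the function $e^{-(n-2)w/2}$ is a supersolution of the problem defining $\varphi$. So it is at least $\varphi$, and \eqref{Lambda} gives $U\ge3\lambda$ on $S_{r_0}$.

From here on all operations are Euclidean. We have
$$A_{g_w}=-\frac2{\a U}\n^2U-\frac12D(dv).$$
By (W2), the function $V=U+C_*\b(r_2^2-r^2)$ therefore satisfies $-\n^2V\in\G$ for a suitable $C_*$. Put $b=\a^{-1}r_2^{\a+1}\|\n V\|$. Since $|\n U|=\frac\a2\lambda z_w/r_2$ on $S_{r_2}$,
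\begin{equation}\label{b}
2\lambda b\le\fm(w)+C_*\b .
\end{equation}

For $\lambda<s\le2\lambda$ let $E_s=\{r\le r_0\}\cup\{V\ge s\}\subset\R^n$, and let $\om\rho(s)^{n-1}$ be the least perimeter of a bounded set containing $E_s$. The function $\rho$ is nonincreasing. Let $s$ be a regular value of $V$. Then $\p E_s=\{V=s\}$ has $H>0$, because $T(-\n^2V)>0$. The field $T(\n^2V)\n V$ has divergence $2\sigma_2(\n^2V)>0$, and its outward flux through a level set is $\int H|\n V|^2$. Hence
\begin{equation}\label{hess}
\int_{\p E_s}H|\n V|^2\le\int_{S_{r_2}}H|\n V|^2=(n-1)\om\a^2b^2 .
\end{equation}

Let $E_s^*\supset E_s$ have least perimeter. It lies in the ball $\{r\le r_2\}$. Its mean curvature vanishes off the contact set $\mathcal C=\p E_s^*\cap\p E_s$, and agrees with that of $\p E_s$ almost everywhere on $\mathcal C$. By Lemma \ref{smooth} with $j=1$ and Theorem \ref{mink},
\begin{equation}\label{minkc}
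\int_{\mathcal C}H\ge(n-1)\om\rho(s)^{n-2}.
\end{equation}
Move $E_s^*$ by the flow of $\n V/|\n V|^2$, cut off outside a small neighborhood of $\p E_s$. At a small time $t$ we obtain a set containing $E_{s+t}$. The first variation formula gives, for almost every $s$,
$$-(n-1)\om\rho^{n-2}\rho'\ge\int_{\mathcal C}\frac H{|\n V|}\ge\Big(\int_{\mathcal C}H\Big)^{3/2}\Big(\int_{\mathcal C}H|\n V|^2\Big)^{-1/2},$$
the second step being H\"older's inequality. By \eqref{hess} and \eqref{minkc}, this means $(\rho^{-\a})'\ge1/b$. Since $\rho^{-\a}$ is monotone, we conclude that $\rho(2\lambda)^\a\le b/\lambda$.

The set $E^*_{2\lambda}$ determines an enclosure of $\p M$, and $U\le2\lambda$ on its boundary. Therefore
$$\Big(\frac{\cA(w)}\om\Big)^{\frac\a{n-1}}\le(2\lambda)^2\rho(2\lambda)^\a\le4\lambda b ,$$
and \eqref{b} completes the proof.
\end{proof}

\begin{prop}\label{quasi}
Let $\sigma>0$. If $\eta$ is small enough, depending only on $g_0$ and $\sigma$, then every $w\in\cW$ with $\max w\le1$ and $\fm(w)\le m_0+1$ satisfies
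$$\Big(\frac{\cA(w)}\om\Big)^{\frac\a{n-1}}\le2\fm(w)+\sigma .$$
\end{prop}
\begin{proof}
Starting from $w_0=w$, apply Proposition \ref{step} with $\e=\eta$ repeatedly. This gives $w_{i+1}=w_i+u_i'$. We stop at the first index $J$ with $\max w_J\ge\Lambda-1$, so that $J\le2\Lambda/\eta$. The constants $C$ below depend only on $g_0$. By \eqref{massup},
$$\fm(w_i)\le\fm(w)+C\eta\qquad(i\le J).$$
By Lemma \ref{area} the sets $K(w_i)$ increase, so their successive differences are disjoint subsets of $M_{r_1}$. All the metrics lie between $e^{-2\Lambda}g_0$ and $g_0$. Lemma \ref{area}, H\"older's inequality and \eqref{L4} now give
\begin{align*}
\cA(w)-\cA(w_J)&\le C\sum_{i<J}\int_{K(w_{i+1})\setminus K(w_i)}|du_i'|\\
&\le C\Big(\sum_{i<J}\int|du_i'|^4\Big)^{1/4}|M_{r_1}|^{3/4}\le C(J\eta^2)^{1/4}\le C\eta^{1/4}.
\end{align*}
It remains to apply Lemma \ref{end} to $w_J$.
\end{proof}

\noindent{\it Proof of \eqref{penrose}.}
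Take $w=0$ in Proposition \ref{quasi} and let $\eta\to0$. We obtain $(\cA(g_0)/\om)^{\a/(n-1)}\le2m_0$. As $\sigma\to0$ in Proposition \ref{density}, $m_0\to m$ and $\cA(g_0)\to\cA(g)$. Since $m_2=m^2$, this is \eqref{penrose}.\qed

\section{The case of equality}

Suppose that $2m=(\cA(g)/\om)^{\a/(n-1)}$, so that $m>0$. Write $K=K(g)$, $A=A_g$ and $T=T(A)$. We show that the error terms in \eqref{mainest} vanish to leading order, and then read off the geometry.

Let $\e=\e_j\to0$. For each $j$ take $g_0$ from Proposition \ref{density} with $\sigma=\e^2$. For large $j$ we have $K(g_0)=K$ and $\cA(g_0)=\cA(g)$, since the minimizers lie in a fixed compact set. Choose $\eta\le\e^2$ so that Proposition \ref{quasi} holds with $\sigma=\e^2$. Carry out the construction of Proposition \ref{step} with $w=0$ and the second choice of $\theta$. Let $u_j$ be the solution of \eqref{pde}, extended by zero, and put $N_j=u_j/\e$. Then $0\le N_j\le1$.

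On any fixed compact set, for large $j$, we have $g_0=g$ and $P=\b g$. Hence, on $\Omega$,
\begin{equation}\label{almost}
\n^2N_j+\frac\b\e\,g=\frac1\e(P+B[u_j])+\frac\e2F(dN_j)\in\G,\qquad\frac\b\e\to0 .
\end{equation}
In particular $\Delta N_j\ge-o(1)$ in the sense of distributions, also across $\Sigma$. By Caccioppoli's inequality, $N_j$ is bounded in $W^{1,2}$ on compact sets. A subsequence converges weakly to a subharmonic function $N\le1$ with zero trace on $\p M$. By the strong maximum principle, $N<1$.

\begin{lem}\label{deficit}
$\int_\Omega\mathcal D\,dv_{\bar g}=o(\e^2)$.
\end{lem}
\begin{proof}
The sets $K(w')$ contain $K$ and lie in a fixed compact set. Any $L^1$ limit of them is a minimizer for $g$, hence equal to $K$. So the volume of $K(w')\setminus K$ tends to $0$. Lemma \ref{area} and the $W^{1,2}$ bound give $\cA(w')\ge\cA(g)-o(\e)$. By Proposition \ref{quasi}, $\fm(w')\ge m-o(\e)$, while $\fm(0)=m+O(\e^2)$. Together with \eqref{yX} and \eqref{X}, this shows that $y=m+O(\e)$ and $X=\a\e m+o(\e)$. The right side of \eqref{mainest} is then $o(\e^2)$.
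\end{proof}

We shall use the following comparison principle. If $B[\e\underline N]\in\G$ on a compact subdomain of $\overline\Omega$, and $\underline N\le N_j$ on its boundary, then $\underline N\le N_j$ throughout the subdomain. Indeed, at a negative interior minimum of $N_j-\underline N$ we would have $B[u_j]\in\G$, contrary to \eqref{orth}.

Fix $\gamma\in(\a/2,\a)$. Since $\d-(\gamma+2)dr\otimes dr\in\G$, the function $\underline N=1-(r_*/r)^\gamma$ is such a barrier on $\{r\ge r_*\}$, for a fixed large $r_*$ and all large $j$. Thus
\begin{equation}\label{lower}
N_j,\ N\ge1-(r_*/r)^\gamma .
\end{equation}
Consider the open set of points of $M\setminus K$ near which the $N_j$ are eventually bounded below by a positive constant. Let $\cO$ be its component containing $\{r>r_*\}$. By \eqref{almost}, Lemma \ref{deficit}, the $W^{1,2}$ bound and weak lower semicontinuity, we have on $\cO$
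\begin{equation}\label{limit}
\n^2N\succeq0,\qquad\dv(T\n N)=\la A,\n^2N\ra=0,\qquad\la A,D(dN)\ra=0 .
\end{equation}
The first two relations hold in the sense of distributions, and the third almost everywhere.

\begin{lem}\label{warp}
On $\cO$ the function $N$ is smooth and $dN\ne0$. With $\nu=dN/|dN|$, there are a constant $m'>0$ and a smooth function $\rho>0$ on $\cO$ such that
$$\n\nu=\kappa(g-\nu\otimes\nu),\qquad d\rho=\kappa\rho\,\nu,\qquad\kappa\rho=\sqrt{1-2m'\rho^{-\a}},\qquad A=m'\rho^{-n/2}D(\nu).$$
\end{lem}
\begin{proof}
We first show that $T\n N$ does not vanish identically on $\cO$. Suppose that it does, and let $f=-r^{-\gamma}$, so that $\n^2f\in\G$ for large $r$. Then
$$\dv\big((1-N)T\n f\big)=(1-N)\la A,\n^2f\ra\ge0 .$$
Test this with a radial cut-off function, supported far out, which first increases from $0$ to $1$ and then decreases to $0$ on $[L,2L]$. The inner transition contributes with a favorable sign, because $T\ge0$. By \eqref{lower}, the outer one contributes $O(L^{\a-2\gamma})$, which tends to $0$. Since $N<1$, we get $A=0$ near infinity. Then $m=0$ by Lemma \ref{blow}, a contradiction.

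Where $T$ is positive definite, $N$ is smooth by \eqref{limit}. Let $\mathcal G$ be the open subset of $\cO$ on which $T>0$ and $dN\neq0$. At almost every point with $T\n N\ne0$, (a) and \eqref{limit} give $A=\mu D(\nu)$ with $\mu>0$, and then $T>0$ by \eqref{TD}. So $\mathcal G\ne\emptyset$. On $\mathcal G$, again by (a),
$$A=\mu D(\nu),\qquad\n^2N=\kappa|dN|D(\nu),\qquad\mu>0,\quad\kappa\ge0 .$$
The second relation gives $\n\nu=\kappa(g-\nu\otimes\nu)$ and $d\log|dN|=(1-\frac n2)\kappa\nu$. The Bianchi identity and \eqref{TD} give $d\log\mu=-\frac n2\kappa\nu$. As $\nu$ is closed, $d\kappa$ is a multiple of $\nu$. By \eqref{ric}, $\Ric(\nu,\nu)=-(n-1)\a\mu$, so the Riccati equation reads $d\kappa=(\a\mu-\kappa^2)\nu$.

It follows that $\rho=(\kappa^2+2\mu)^{-1/2}$ satisfies $d\rho=\kappa\rho\,\nu$. On a component of $\mathcal G$ we therefore have
$$\mu=m'\rho^{-n/2},\qquad|dN|=c\,\rho^{1-n/2},\qquad|d\rho|^2=1-2m'\rho^{-\a}\le1,$$
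with positive constants $m'$ and $c$. Along a path of finite length in this component $\rho$ stays bounded, so $\mu$ and $|dN|$ stay bounded below. Hence such a path cannot leave $\mathcal G$ without leaving $\cO$. Since $\cO$ is connected, $\mathcal G=\cO$.
\end{proof}

\noindent{\it Proof of the rigidity statement in Theorem \ref{main}.}
We have $N<1$ on $M$, and $N\to1$ at infinity. So for $s$ close to $1$, the set $\{N>s\}$ is a neighborhood of infinity in $\cO$, foliated by compact level sets of $N$. By Lemma \ref{warp} the metric there is
$$\frac{d\rho^2}{1-2m'\rho^{-\a}}+\rho^2g_\Sigma$$
for a closed connected manifold $(\Sigma,g_\Sigma)$, and $\rho\to\infty$ at infinity. The curvature decays faster than quadratically, so $g_\Sigma$ has constant curvature $1$. The end is simply connected, so $\Sigma$ is the unit sphere. The invariance of the mass gives $m'=m$.

Let $\rho_*\ge(2m)^{1/\a}$ be the least number such that this Schwarzschild region extends inside $\cO$ to $\{\rho>\rho_*\}$. Suppose that $\rho_*>(2m)^{1/\a}$. As $\rho\downarrow\rho_*$, the spheres converge to an immersed, strictly convex sphere. It does not touch $K$, by the maximum principle for the minimal hypersurface $\p K$. It is embedded: at a double point the two sheets would have opposite normals, and by strict convexity their exterior sides would overlap.

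Let $d$ be the distance from a slightly smaller parallel sphere. On the compact shell between that sphere and $\{\rho=\rho_*+1\}$ we have $\n^2d\in\G$. On the outer sphere the $N_j$ are eventually bounded below by a positive constant. The comparison principle gives $N_j\ge cd$ on the shell for large $j$, with $c>0$ independent of $j$. So $\cO$ contains a neighborhood of the limit sphere. By Lemma \ref{warp} the Schwarzschild region extends beyond it, a contradiction.

Thus $M\setminus K$ contains a full Schwarzschild exterior. Its complement $K_*$ is the decreasing limit of enclosures whose areas tend to $\om(2m)^{(n-1)/\a}=\cA(g)$. So $K_*$ is a minimizer, and it agrees with $K$ up to a null set. A point of $K_*\setminus K$ would then lie on the limit of the spheres, and an open piece of this limit would contribute nothing to the perimeter of $K_*$. This would give $|\p K_*|<\cA(g)$, which is impossible. Hence $M\setminus K$ is the Schwarzschild exterior.\qed

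\medskip\noindent{\it Proof of Corollary \ref{cor}.}
If $\p M$ is strictly outer-minimizing, then $\p K(g)=\p M$ and $\cA(g)=|\p M|_g$, so Theorem \ref{main} applies. Conversely, $g_m$ has $m_2=m^2$ and its horizon has area $\om(2m)^{(n-1)/\a}$, which gives equality.\qed

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 51--85.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.

\bibitem{Bray} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

\bibitem{BL} H. L. Bray and D. A. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009), 81--106.

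\bibitem{dSG} A. de Sousa and F. Gir\~ao, \emph{The Gauss-Bonnet-Chern mass of higher codimension graphical manifolds}, arXiv:1509.00456.

\bibitem{GWW} Y. Ge, G. Wang and J. Wu, \emph{A new mass for asymptotically flat manifolds}, Adv. Math. \textbf{266} (2014), 84--119.

\bibitem{GWW2} Y. Ge, G. Wang and J. Wu, \emph{The Gauss-Bonnet-Chern mass of conformally flat manifolds}, Int. Math. Res. Not. IMRN (2014), 4855--4878.

\bibitem{Gr} M. Gromov, \emph{Plateau-Stein manifolds}, Cent. Eur. J. Math. \textbf{12} (2014), 923--951.

\bibitem{Guan} B. Guan, \emph{Conformal metrics with prescribed curvature functions on manifolds with boundary}, Amer. J. Math. \textbf{129} (2007), 915--942.

\bibitem{GVW} P. Guan, J. Viaclovsky and G. Wang, \emph{Some properties of the Schouten tensor and applications to conformal geometry}, Trans. Amer. Math. Soc. \textbf{355} (2003), 925--933.

\bibitem{H} M. Herzlich, \emph{Computing asymptotic invariants with the Ricci tensor on asymptotically flat and asymptotically hyperbolic manifolds}, Ann. Henri Poincar\'e \textbf{17} (2016), 3605--3617.

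\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{Lam} M.-K. G. Lam, \emph{The graphs cases of the Riemannian positive mass and Penrose inequalities in all dimensions}, arXiv:1010.4256.

\bibitem{LWX} H. Li, Y. Wei and C. Xiong, \emph{The Gauss-Bonnet-Chern mass for graphic manifolds}, arXiv:1304.6561.

\bibitem{LN} Y. Y. Li and L. Nguyen, \emph{A generalized mass involving higher order symmetric function of the curvature tensor}, arXiv:1211.3676.

\bibitem{SWZ} P. Sternberg, G. Williams and W. P. Ziemer, \emph{$C^{1,1}$-regularity of constrained area minimizing hypersurfaces}, J. Differential Equations \textbf{94} (1991), 83--94.

\bibitem{Tr} N. S. Trudinger, \emph{On new isoperimetric inequalities and symmetrization}, J. Reine Angew. Math. \textbf{488} (1997), 203--220.

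\bibitem{WW} G. Wang and J. Wu, \emph{Chern's magic form and the Gauss-Bonnet-Chern mass}, Math. Z. \textbf{287} (2017); arXiv:1510.03036.

\end{thebibliography}

\end{document}
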